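\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainresult}{Theorem}
\renewcommand{\themainresult}{\Alph{mainresult}}
\newtheorem{maincorollary}[mainresult]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{\mathcal H}
\newcommand{\Eo}{\mathcal E^1}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Sb}{\overline S}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ddbar}{\sqrt{-1}\,\partial\bar\partial}

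\title[Scalar curvature functions of a K\"ahler class]
{A Variational Characterization of the Scalar Curvature Functions of a K\"ahler Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which smooth functions occur, up to symplectomorphism, as scalar curvatures in a given K\"ahler class. A nonconstant function with the correct mean occurs exactly when a functional built from the $K$-energy and the distribution of the function is $d_1$-coercive, or equivalently geodesically stable. The only exceptions come from metrics whose scalar curvature is a monotone function of a Killing potential. For a polarized manifold the criterion can be checked on test configurations. We also characterize the classes that contain a metric with $a<\Scal<b$, and prove that such metrics form a contractible space. The case $(a,b)=(0,\infty)$ is Sha's criterion for positive scalar curvature. As an application, every K\"ahler class on a non-uniruled compact K\"ahler manifold with $c_1\neq0$ contains a metric of negative scalar curvature.
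\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Scalar curvature in a K\"ahler class}

Kazdan and Warner described the scalar curvature functions of Riemannian metrics on a closed manifold \cite{KW75}. Inside a K\"ahler class the question is far more rigid. Already for a constant function it is the Yau--Tian--Donaldson problem, which is governed by the Mabuchi $K$-energy \cite{BDL20,CC21b,Tru26}.

Sha showed that the $K$-energy also governs positivity \cite[Theorem~A]{Sha26a}. A class of positive total scalar curvature contains a positive scalar curvature (PSC) K\"ahler metric exactly when a shifted $K$-energy is $d_1$-coercive, or equivalently uniformly geodesically stable. These metrics then form a contractible space. The criterion was restated in terms of $K$-stability in \cite{Sha26b}; see \cite{Sha26c} for surfaces. The method rests on prescribing a positive measure $\Scal(\omega_\phi)\,\omega_\phi^n$, and it controls the scalar curvature only from below.

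A second recent advance concerns the $L^2$-norm of the scalar curvature. Hisamoto \cite{His26} proved Donaldson's conjecture \cite{Don05} on the infimum of the Calabi functional. Li and Wang \cite{LW26} independently identified this infimum with Xia's invariant \cite{Xia21}, and proved that the strict sublevel sets are path connected.

Positivity and an $L^2$-bound are two particular conditions on the distribution of the scalar curvature. In this paper we treat the whole distribution, and then prescribe the function itself.

\subsection{The prescribed scalar curvature equation}

Let $X$ be a compact connected K\"ahler manifold of dimension $n\geq1$, and let $\omega$ be a K\"ahler form in a class $\alpha$. Put $\omega_\phi=\omega+\ddbar\phi$ and $\mu_\phi=\omega_\phi^n/\alpha^n$, and let $\Hp$ be the set of smooth $\phi$ with $\omega_\phi>0$. We write $\Scal(\omega)=\tr_\omega\Ric(\omega)$, with mean $\Sb$ of either sign.

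Given $f\in C^\infty(X)$ with $\int f\,\mu_0=\Sb$, we look for $\phi\in\Hp$ and a diffeomorphism $\Psi$ isotopic to the identity such that
\begin{equation}\label{eq:main}
\Psi^*\omega_\phi=\omega,\qquad \Scal(\omega_\phi)\circ\Psi=f.
\end{equation}
In the Donaldson--Fujiki picture \cite{Don97}, this asks for the image of the moment map on a complexified orbit.

For a function $g$ on a probability space, let $\bar g$ be its mean, and let $g^*$ be the nondecreasing function on $(0,1)$ with the same distribution. A \emph{profile} is a bounded nondecreasing function on $(0,1)$ with mean $\Sb$. For $\phi\in\Hp$, let $\lambda_\phi$ be the nondecreasing rearrangement of the velocity of the geodesic from $0$ to $\phi$. It extends continuously to the finite-energy space $(\Eo,d_1)$; see Lemma~\ref{lem:lambda}. With $\M$ the $K$-energy, we attach to a profile $q$ the functionals
\[
N_q(\phi):=\int_0^1(q-\Sb)\,\lambda_\phi\,ds,\qquad \F_q:=\M+N_q .
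\]

Let $E$ be the Aubin--Yau energy and $\Eo_0=\{E=0\}\subset\Eo$. A \emph{ray} is a nonconstant finite-energy geodesic ray $\ell$ in $\Eo_0$ with $\ell_0=0$. For a functional $\F$ we put $\F\{\ell\}=\lim_{t\to\infty}\F(\ell_t)/t$. We call $\F$
\begin{itemize}
\item \emph{$d_1$-coercive} if $\F\geq\delta\,d_1(0,\cdot)-C$ on $\Eo_0$ for some $\delta,C>0$;
\item \emph{uniformly geodesically stable} if, for some $\delta>0$, every ray has $\F\{\ell\}\geq\delta\,d_1(0,\ell_1)$;
\item \emph{geodesically stable} if every ray has $\F\{\ell\}>0$.
\end{itemize}
Suppose that $\alpha=2\pi c_1(L)$. A normal ample test configuration $\mathcal T$ has a non-Archimedean $K$-energy $\M^{\rm NA}(\mathcal T)$ and a Duistermaat--Heckman measure \cite{BHJ17}, whose quantile function we denote by $\lambda_{\mathcal T}$. We call $\F_q$ \emph{uniformly $K$-stable} if, for some $\delta>0$ and all $\mathcal T$,
\begin{equation}\label{eq:alg}
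\M^{\rm NA}(\mathcal T)+\int_0^1(q-\Sb)\lambda_{\mathcal T}\,ds\;\geq\;\delta\,\|\lambda_{\mathcal T}-\bar\lambda_{\mathcal T}\|_{L^1}.
\end{equation}

A K\"ahler metric is \emph{of Killing type} if its scalar curvature is $G\circ h$, where $h$ is a nonconstant Killing potential and $G$ is nondecreasing.

\begin{mainresult}\label{thm:A}
Let $f\in C^\infty(X)$ be nonconstant with $\int f\,\mu_0=\Sb$, and let $q=f^*$. The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item equation \eqref{eq:main} has a smooth solution with $\omega_\phi$ not of Killing type;
\item $\F_q$ is $d_1$-coercive;
\item $\F_q$ is uniformly geodesically stable;
\item $\F_q$ is geodesically stable.
\end{enumerate}
If $\alpha=2\pi c_1(L)$, they are also equivalent to:
\begin{enumerate}[label=\textup{(\roman*)},start=5]
\item $\F_q$ is uniformly $K$-stable.
\end{enumerate}
A solution of Killing type can exist only if $\F_q\{\ell\}\geq0$ for all rays, with equality for some ray.
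\end{mainresult}

If no nonzero holomorphic vector field on $X$ has a zero, then no metric is of Killing type, and (i) simply says that \eqref{eq:main} is solvable. Solvability then depends only on the distribution of $f$. In general the exception cannot be dropped, because every extremal metric with nonconstant scalar curvature is of Killing type. Metrics of Killing type satisfy a weighted constant scalar curvature equation in the sense of Lahdili \cite{Lah19}; we do not study their existence here.

The stability inequalities are linear in $q$. Hence the stable profiles form a convex set, an analogue of Kirwan's moment polytope.

\subsection{Convex constraints on the scalar curvature}

Put
\[
Q_g(s):=\int_s^1(g^*-\bar g)\,ds',\qquad 0\leq s\leq1 .
\]
We say that $g$ is \emph{strictly majorized} by a nonconstant profile $q$ if $Q_g\leq\kappa\,Q_q$ for some $\kappa<1$. For a set $\Q$ of nonconstant profiles, let $\Hp_\Q$ consist of those $\phi\in\Hp$ for which $\Scal(\omega_\phi)$, as a function on $(X,\mu_\phi)$, is strictly majorized by a member of $\Q$. Put $N_\Q=\sup_{q\in\Q}N_q$ and $\F_\Q=\M+N_\Q$. Uniform $K$-stability of $\F_\Q$ means \eqref{eq:alg} with the supremum over $q\in\Q$ on the left.

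\begin{mainresult}\label{thm:B}
Let $\Q$ be a nonempty convex set of nonconstant profiles. The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Hp_\Q$ is nonempty;
\item $\F_\Q$ is $d_1$-coercive;
\item $\F_\Q$ is uniformly geodesically stable;
\item $\F_\Q$ is geodesically stable.
\end{enumerate}
If $\alpha=2\pi c_1(L)$ and $\Q$ is uniformly bounded, they are also equivalent to:
\begin{enumerate}[label=\textup{(\roman*)},start=5]
\item $\F_\Q$ is uniformly $K$-stable.
\end{enumerate}
When \textup{(i)} holds, $\Hp_\Q/\R$ is contractible in the $C^\infty$-topology.
\end{mainresult}

For real numbers $a<\Sb<b$, define
\begin{gather*}
N_{a,b}(\phi):=\min_{\tau\in\R}\int_0^1\bigl[(b-\Sb)(\lambda_\phi-\tau)_++(\Sb-a)(\lambda_\phi-\tau)_-\bigr]ds,\\
N_{a,\infty}(\phi):=(\Sb-a)\bigl(\sup\phi-E(\phi)\bigr),\qquad
N_{-\infty,b}(\phi):=(b-\Sb)\bigl(E(\phi)-\inf\phi\bigr).
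\end{gather*}

\begin{maincorollary}\label{cor:C}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Let $-\infty\leq a<\Sb<b\leq\infty$, with $a$ or $b$ finite. The class $\alpha$ contains a K\"ahler metric with $a<\Scal<b$ if and only if $\M+N_{a,b}$ is $d_1$-coercive, if and only if it is geodesically stable. These metrics then form a contractible space.
\item Let $f\in C^\infty(X)$ be nonconstant, with range $[a,b]$. There are $\phi\in\Hp$ and a diffeomorphism $\Psi$ with $\Scal(\omega_\phi)\circ\Psi=f$ if and only if $a<\Sb<b$ and $\M+N_{a,b}$ is geodesically stable.
\end{enumerate}
\end{maincorollary}

Part (2) is a Kazdan--Warner theorem for K\"ahler classes, and it has no exceptional case. For $(a,b)=(0,\infty)$, the functional in part (1) is that of \cite{Sha26a}, up to normalization and a bounded term. We thus recover the PSC criterion and the contractibility statement of that paper. We do not reprove the solvability of its measure equation.

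\begin{maincorollary}\label{cor:D}
Let $1\leq p\leq\infty$, let $p'$ be the conjugate exponent, and put $|\ell|_{p'}=\inf_{c\in\R}\|\lambda_{\ell_1}-c\|_{L^{p'}}$. Then
\[
\inf_{\phi\in\Hp}\|\Scal(\omega_\phi)-\Sb\|_{L^p(\mu_\phi)}
=\max\Bigl\{0,\ \sup_{|\ell|_{p'}<\infty}\frac{-\M\{\ell\}}{|\ell|_{p'}}\Bigr\},
\]
and every nonempty strict sublevel set of this norm in $\Hp/\R$ is contractible. If $p=\infty$ and $\alpha=2\pi c_1(L)$, the supremum may be taken over test configurations.
\end{maincorollary}

For $p=2$ the formula is due to \cite{His26,LW26}, together with \cite{Xia21}, and \cite{His26} proves it with test configurations. For $p\neq2,\infty$ we obtain only the version with rays. Almost constant scalar curvature on $K$-semistable manifolds is also studied in \cite{TZ26}, and we claim no priority for the case where the infimum vanishes.

\subsection{The sign of the scalar curvature}

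Positive total scalar curvature does not force a class to contain a PSC metric; see the discussion in \cite[Section~1.4]{Sha26a}. On a non-uniruled manifold the negative sign behaves differently.

\begin{mainresult}\label{thm:E}
Assume that $c_1(X)\neq0$ in $H^2(X,\R)$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $K_X$ is pseudoeffective, then every K\"ahler class contains a metric of negative scalar curvature.
\item If $\Ric(\omega)+\ddbar\chi\geq0$ for a quasi-psh function $\chi$ with $e^{-\chi}\in L^p$ for some $p>1$, then every K\"ahler class contains a PSC metric.
\end{enumerate}
In both cases these metrics form a contractible space in each class.
\end{mainresult}

By Ou's theorem \cite{Ou25}, the hypothesis in (1) says that $X$ is not uniruled. Part (2) needs only Sha's criterion. It applies when some effective $\mathbb Q$-divisor $\Delta\sim_{\mathbb Q}-K_X$ makes $(X,\Delta)$ klt. This includes the toric manifolds of \cite{Sha26a}, although we do not assert torus invariance.

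\subsection*{On the methods}

All a priori estimates come from Chen--Cheng \cite{CC21a}. The closest existence arguments are those of \cite{His26,LW26}, where degree theory is applied to an equation coupling the scalar curvature to a geodesic velocity. Here that equation is replaced by a bounded convex-valued constraint, from which we make a smooth selection. The distribution of geodesic velocities was studied by Berndtsson \cite{Ber09}, and rearrangement-invariant actions by Lempert \cite{Lem20b}. Our use of Katok's lemma follows \cite{Lem20a}. Moving $f$ by diffeomorphisms until a local argument applies is the idea of Kazdan and Warner; in our setting $f$ can only be moved close in the weak topology.

Only the statements about test configurations depend on the recent preprint \cite{Tru26}.

\subsection*{Organization of the paper}

Section~\ref{sec:var} constructs $N_q$ and shows that existence implies coercivity. Section~\ref{sec:exist} proves the converse for finitely many profiles. Theorem~\ref{thm:B} is proved in Section~\ref{sec:stab}, Theorem~\ref{thm:A} in Section~\ref{sec:presc}, and the remaining results in Section~\ref{sec:appl}.

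\section{The variational approach}\label{sec:var}

\subsection{Finite-energy space}

We normalize $E(0)=\M(0)=0$ and
\[
DE(\phi)[u]=\int u\,\mu_\phi,\qquad D\M(\phi)[u]=-\int u\,(\Scal(\omega_\phi)-\Sb)\,\mu_\phi .
\]
For a closed real $(1,1)$-form $\theta$, set
\[
nE^\theta(\phi)=\frac1{\alpha^n}\int\phi\,\theta\wedge\Theta_\phi,\qquad
\Theta_\phi=\sum_{j=0}^{n-1}\omega_\phi^j\wedge\omega^{n-1-j}.
\]
With $\Ent(\phi)=\int\log(\mu_\phi/\mu_0)\,\mu_\phi$, one has
\begin{equation}\label{eq:CT}
\M=\Ent+\Sb E-nE^{\Ric(\omega)}.
\end{equation}
Geodesics always mean plurisubharmonic geodesics, and we write $\Delta_\phi$ and $\tr_\phi$ for the complex Laplacian and the trace of $\omega_\phi$. We use four known results.

\begin{enumerate}[label=\textup{(F\arabic*)},leftmargin=*]
\item \cite{Che00,CTW17,Dar15} The geodesic $u_t$ from $\psi\in\Hp$ to $\phi\in\Hp$ is $C^{1,1}$, and
\[
d_1(\psi,\phi)=\int|\dot u_0|\,\mu_\psi=\int|\dot u_1|\,\mu_\phi .
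\]
Without absolute values these integrals equal $E(\phi)-E(\psi)$, and with squares they equal $d_2(\psi,\phi)^2$. The space $\Eo$ is the $d_1$-completion of $\Hp$, and its geodesics have constant speed. The energy $E$ is $1$-Lipschitz and affine along geodesics. Moreover $d_1(\psi,\phi)=E(\psi)+E(\phi)-2E(P(\psi,\phi))$, where $P(\psi,\phi)$ is the largest $\omega$-psh minorant of $\psi$ and $\phi$.

\item \cite{BB17} For $\psi,\phi,u_t$ as above, $\M(\phi)-\M(\psi)\geq D\M(\psi)[\dot u_0]$. The same inequality holds for $nE^\eta-cE$, where $\eta$ is K\"ahler and $c\in\R$, since this functional is also convex along geodesics.

\item \cite{BDL17} Formula \eqref{eq:CT} extends $\M$ to a lower semicontinuous, geodesically convex functional on $\Eo$. Each $E^\theta$ is continuous and bounded on bounded sets. Every $\phi\in\Eo$ is a limit of $\phi_j\in\Hp$ with $\M(\phi_j)\to\M(\phi)$. Bounded sets on which $\M$ is bounded above are relatively compact. Geodesics depend continuously on their endpoints, and $d_1(\psi,\cdot)$ is convex along them.

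\item \cite{CC21a} Let $\phi\in\Hp$ with $\sup\phi=0$, and suppose that
\[
\Delta_\phi\log(\mu_\phi/\mu_0)=\tr_\phi\theta-g
\]
for a smooth closed real $(1,1)$-form $\theta$ and a smooth function $g$. Then for each $p<\infty$ one has $\|\phi\|_{W^{4,p}}\leq C$ and $C^{-1}\omega\leq\omega_\phi\leq C\omega$. Here $C$ depends only on $(X,\omega)$, on $p$, and on upper bounds for $\sup|\theta|$, $\sup|g|$ and $\Ent(\phi)$.
\end{enumerate}

\subsection{Rearrangements}

Let $\mu$ be a probability measure on $X$ with positive continuous density, and write $\hat g=g-\bar g$. For $v\in L^1(\mu)$, the function $Q_v$ is concave and vanishes at $0$ and $1$. Its maximum is $\frac12\|\hat v\|_{L^1}$, and its endpoint slopes are $\bar v-\inf v$ and $\bar v-\sup v$. For $0<s<1$,
\begin{equation}\label{eq:Q}
Q_v(s)=\min_{\tau\in\R}\int\bigl[s(v-\tau)_++(1-s)(v-\tau)_-\bigr]d\mu ,
\end{equation}
the minimum being attained at $\tau=v^*(s)$. For a nonconstant profile $q$ and bounded $g$, put
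\[
\|g\|_{q,\mu}:=\sup_{0<s<1}\frac{Q_g(s)}{Q_q(s)},\qquad
\langle q,v\rangle:=\int_0^1(q-\Sb)v^*\,ds=\int Q_v\,dq=\int Q_q\,dv^* .
\]
Thus $g$ is strictly majorized by $q$ exactly when $\|g\|_{q,\mu}<1$.

\begin{lemma}\label{lem:gauge}
There are constants $c_q,C_q>0$ for which the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The functional $\|\cdot\|_{q,\mu}$ is sublinear and unchanged by adding constants, and
\[
\osc g/\osc q\leq\|g\|_{q,\mu}\leq C_q\osc g .
\]
If $\mu'\leq c\mu$, then $\|g\|_{q,\mu'}\leq c\|g\|_{q,\mu}$.
\item $\int\hat g\,v\,d\mu\leq\|g\|_{q,\mu}\langle q,v\rangle$, and $\langle q,v\rangle\geq c_q\|\hat v\|_{L^1}$.
\item $\langle q,v\rangle=\sup\bigl\{\int\hat g\,v\,d\mu:\ g\in C^\infty(X),\ \|g\|_{q,\mu}<1\bigr\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Sublinearity and the dependence on $\mu$ follow from \eqref{eq:Q}. Comparing endpoint slopes gives the lower bound in (a). By concavity,
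\[
\tfrac12\min(s,1-s)\|\hat v\|_{L^1}\leq Q_v(s)\leq\min(s,1-s)\osc v .
\]
This gives the upper bound in (a) and the second claim in (b). The first claim in (b) follows from the Hardy--Littlewood inequality $\int\hat g\,v\,d\mu\leq\int(g^*-\bar g)v^*\,ds=\int Q_g\,dv^*$.

For (c), write $v=v^*\circ\beta$ with $\beta:X\to(0,1)$ measure preserving \cite{Ryf70}. The function $g_0=q\circ\beta$ satisfies $\int\hat g_0v\,d\mu=\langle q,v\rangle$. Choose smooth $g_k\to g_0$ in $L^1$ with values in $[\inf q,\sup q]$. Then $Q_{g_k}\to Q_q$ uniformly by \eqref{eq:Q}. Near $s=0$ we have $Q_{g_k}(s)\leq s(\bar g_k-\inf q)$, while $Q_q(s)/s\to\Sb-\inf q>0$. The same argument applies near $s=1$, so $\limsup\|g_k\|_{q,\mu}\leq1$. Now use $\kappa g_k$ and let $\kappa\uparrow1$.
\end{proof}

\subsection{The functional $N_q$}

\begin{lemma}\label{lem:lambda}
There is a continuous map $\lambda:\Eo\times\Eo\to L^1(0,1)$ which equals $\dot u_0^*=\dot u_1^*$ on smooth pairs. Put $\lambda_\phi=\lambda(0,\phi)$ and $N_q(\psi,\phi)=\langle q,\lambda(\psi,\phi)\rangle$. Then:
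\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|\lambda(\psi,\phi)-\tau\|_{L^1}=d_1(\psi+\tau,\phi)$ for $\tau\in\R$, and $\lambda(\psi,\phi)$ has mean $E(\phi)-E(\psi)$.
\item $\inf\lambda_\phi=\inf\phi$ and $\sup\lambda_\phi=\sup\phi$. Along a geodesic with $u_0=0$ one has $\lambda_{u_t}=t\lambda_{u_1}$.
\item $N_q(\psi,\phi)$ is unchanged by adding constants, is $(\osc q)$-Lipschitz in each variable, satisfies the triangle inequality, and is geodesically convex in $\phi$. On $\Eo_0$ it is at least $c_q\,d_1(\psi,\phi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For smooth pairs, apply (F1) to the geodesic $u_t+(1-t)\tau$. This gives (a) for both $\dot u_0^*$ and $\dot u_1^*$. A distribution is determined by the integrals of $|\cdot-\tau|$, so the two rearrangements agree. By \eqref{eq:Q},
\begin{equation}\label{eq:Qd}
Q_{\lambda(\psi,\phi)}(s)=\inf_\tau\Bigl[\tfrac12d_1(\psi+\tau,\phi)+(s-\tfrac12)\bigl(E(\phi)-E(\psi)-\tau\bigr)\Bigr].
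\end{equation}
The right side is $1$-Lipschitz in $\psi$ and in $\phi$. Along a $d_1$-convergent sequence these concave functions therefore converge uniformly on $[0,1]$. Their derivatives converge almost everywhere. The $L^1$-norms of the derivatives also converge, being twice the maxima. Hence the derivatives converge in $L^1$. This defines the continuous extension, and (a) and \eqref{eq:Qd} persist.

By (a) and (F1), $\lambda_\phi\geq\tau$ is equivalent to $d_1(\tau,\phi)=E(\phi)-\tau$. This means $P(\tau,\phi)=\tau$, that is, $\phi\geq\tau$. The supremum is treated in the same way. Since $u_t-t\tau$ is a geodesic, $d_1(t\tau,u_t)=t\,d_1(\tau,u_1)$. This proves (b).

The right side of \eqref{eq:Qd} inherits the triangle inequality from $d_1$. The bracket is convex in $t$ when $\phi$ runs along a geodesic and $\tau$ is affine in $t$, so its infimum over $\tau$ is geodesically convex. Integrating against $dq$ and using Lemma~\ref{lem:gauge}(b) gives (c).
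\end{proof}

By (c), coercivity of $\F_q$ does not depend on the reference metric. We also record Tian's inequality
\begin{equation}\label{eq:Tian}
\Ent\geq\delta_0\,d_1(0,\cdot)-C\qquad\text{on }\Eo_0 .
\end{equation}
Indeed, for smooth $\phi\in\Eo_0$ and small $\beta>0$, Jensen's inequality and uniform Skoda integrability give $\Ent(\phi)\geq\beta(\sup\phi-\int\phi\,\mu_\phi)-C$. Moreover $\int\phi\,\mu_\phi\leq E(\phi)=0$, and $d_1(0,\phi)=\|\lambda_\phi\|_{L^1}\leq2\sup\phi$. The general case follows from (F3).

\subsection{$d_1$-coercivity from existence}

\begin{proposition}\label{prop:nec}
Let $\psi\in\Hp$ and $\kappa\geq\|\Scal(\omega_\psi)\|_{q,\mu_\psi}$. Then
\[
\M(\phi)+\kappa N_q(\psi,\phi)\geq\M(\psi)\qquad\text{for all }\phi\in\Eo .
\]
In particular, $\F_q$ is bounded below if $\kappa=1$, and $d_1$-coercive if $\kappa<1$.
\end{proposition}

\begin{proof}
For smooth $\phi$, combine (F2) with Lemma~\ref{lem:gauge}(b) for $v=\dot u_0$. The inequality extends to $\Eo$ by (F3). Lemma~\ref{lem:lambda}(c) gives the last sentence.
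\end{proof}

\section{A priori estimates and existence}\label{sec:exist}

In this section $q_1,\dots,q_k$ are nonconstant profiles, $\Q'$ is their convex hull, and $N=\max_iN_{q_i}$.

\subsection{A smooth selection}

Let $\Hp^2$ be the set of $C^2$ functions with $\omega_\phi>0$, with the $C^2$-topology. For $\phi\in\Hp^2$, let $u_t$ be the geodesic from $0$ to $\phi$, that is, the upper envelope of subgeodesics. It is convex in $t$, and $\phi-(1-t)\sup\phi\leq u_t\leq t\phi$. So the left derivative $v_\phi:=\dot u_1$ exists and is bounded.

\begin{lemma}\label{lem:select}
For every $\varepsilon>0$ there is a map $\Hp^2\ni\phi\mapsto f_\phi\in C^\infty(X)$ with the following properties. Locally it is a finite combination of fixed smooth functions with continuous coefficients. On $(X,\mu_\phi)$, the function $f_\phi$ is strictly majorized by a member of $\Q'$, and
\begin{equation}\label{eq:select}
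\int\hat f_\phi\,v_\phi\,\mu_\phi>N(0,\phi)-\varepsilon .
\end{equation}
\end{lemma}

\begin{proof}
We first show that $\phi\mapsto v_\phi$ is continuous for the supremum norm. Suppose that $\omega_{\phi'}\geq(1-r)\omega_\phi$ with $0<r<1$, and put $\chi=\phi'-(1-r)\phi$. Then $r\omega+\ddbar\chi\geq0$, so
\[
w_t=(1-r)u_t+\chi-(1-t)\sup\chi
\]
is a subgeodesic with $w_0\leq0$ and $w_1=\phi'$. It lies below the geodesic from $0$ to $\phi'$. Hence $v_{\phi'}\leq(1-r)v_\phi+\sup\chi$. Exchanging $\phi$ and $\phi'$ gives the continuity. In particular $v_\phi^*=\lambda_\phi$ on all of $\Hp^2$, by density.

By Lemma~\ref{lem:gauge}(c), each $\phi$ admits a smooth $f$ satisfying the majorization condition and \eqref{eq:select}. By Lemma~\ref{lem:gauge}(a) and the continuity just proved, the same $f$ works on a neighborhood of $\phi$. For fixed $\phi$ both conditions are convex in $f$, because $Q_f$ is convex in $f$ and $Q_q$ is affine in $q$. A locally finite partition of unity on the metric space $\Hp^2$ gives the map.
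\end{proof}

Note that $\osc f_\phi\leq\max_i\osc q_i$ for all $\phi$. On each compact subset of $\Hp^2$, the functions $f_\phi$ are bounded in every $C^m$.

\subsection{The continuity path}

\begin{proposition}\label{prop:exist}
Suppose that $\M+N(0,\cdot)$ is $d_1$-coercive. For every $\psi\in\Hp$ and $\varepsilon>0$ there is $\phi\in\Hp_{\Q'}$ with
\[
\M(\phi)+N(\psi,\phi)\leq\M(\psi)+\varepsilon .
\]
\end{proposition}

\begin{proof}
After changing the reference metric we may assume that $\psi=0$. Take $f_\phi$ from Lemma~\ref{lem:select}. Fix $\Lambda>0$ such that $\eta=\Ric(\omega)+\Lambda\omega$ is K\"ahler.

\emph{Step 1: a compact homotopy.} Let $\mathcal B=\{F\in C^{4,\gamma}:\int F\mu_0=0\}$, where $0<\gamma<1$. For $F\in\mathcal B$, let $\phi$ be the potential with $E(\phi)=0$ and $\mu_\phi$ proportional to $e^F\mu_0$. By Yau's theorem and its estimates \cite{Yau78}, $F\mapsto\phi$ is continuous into $C^{6,\gamma}$. It maps bounded sets to bounded sets on which $\omega_\phi$ is uniformly positive, hence to relatively compact subsets of $\Hp^2$.

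For $t\in[0,2]$ put $\rho=t-1$, and define $T(t,F)\in\mathcal B$ by
\[
\Delta_\phi T=
\begin{cases}
t\Lambda(n-\tr_\phi\omega),&0\leq t\leq1,\\
(1-\rho)\Lambda(n-\tr_\phi\omega)+\rho\bigl(\tr_\phi\Ric(\omega)-\Sb-\hat f_\phi\bigr),&1\leq t\leq2.
\end{cases}
\]
Here $\hat f_\phi$ is centered with respect to $\mu_\phi$, so the right side has mean zero. By Schauder theory, $T$ is continuous and maps bounded sets to bounded subsets of $C^{6,\gamma}$. Thus $T$ is compact, and $T(0,\cdot)=0$. Fixed points are smooth by bootstrapping. We show that they are bounded in $\mathcal B$.

\emph{Step 2: the range $t\leq1$.} At a fixed point, $F-t\Lambda\phi$ is $\Delta_\phi$-harmonic, hence constant. So $\mu_\phi=e^{t\Lambda\phi+c}\mu_0$, and the maximum principle gives $F=0$.

\emph{Step 3: an entropy bound for $t\geq1$.} Let $c=\Sb+n\Lambda$ and $\mathcal J=nE^\eta-cE$. Since $\Scal(\omega_\phi)=\tr_\phi\Ric(\omega)-\Delta_\phi F$, a fixed point satisfies
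\begin{equation}\label{eq:path}
\Scal(\omega_\phi)-\Sb-(1-\rho)(\tr_\phi\eta-c)=\rho\hat f_\phi .
\end{equation}
The differential of $\M+(1-\rho)\mathcal J$ at $\phi$ is therefore $u\mapsto-\rho\int u\hat f_\phi\,\mu_\phi$. Apply (F2) along the geodesic from $\phi$ to $0$, whose initial velocity is $-v_\phi$. With \eqref{eq:select} this gives
\begin{equation}\label{eq:key}
(1-\rho)(\M+\mathcal J)(\phi)+\rho\bigl(\M(\phi)+N(0,\phi)\bigr)\leq\rho\varepsilon .
\end{equation}
By \eqref{eq:CT},
\[
(\M+\mathcal J)(\phi)=\Ent(\phi)+\Lambda\Bigl(E(\phi)-\int\phi\,\mu_\phi\Bigr)\geq\Ent(\phi).
\]
Both functionals in \eqref{eq:key} are thus coercive, by \eqref{eq:Tian} and the hypothesis. Hence $d_1(0,\phi)\leq C$. Since $N\geq0$, \eqref{eq:key} also gives $\M(\phi)\leq\varepsilon+|\mathcal J(\phi)|$. Now (F3) yields $\Ent(\phi)\leq C$.

\emph{Step 4: higher estimates.} The fixed point equation has the form in (F4), with
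\[
\theta=\rho\Ric(\omega)-(1-\rho)\Lambda\omega,\qquad g=\rho(\Sb+\hat f_\phi)-(1-\rho)n\Lambda .
\]
Both are uniformly bounded. So $\phi$ is bounded in $W^{4,p}$ and $\omega_\phi\geq C^{-1}\omega$. The potentials therefore lie in a compact subset of $\Hp^2$, on which $f_\phi$ is bounded in every $C^m$. Bootstrapping in the equations for $F$ and $\phi$ bounds $F$ in $\mathcal B$.

The Leray--Schauder theorem \cite[Theorem~11.6]{GT01} now gives a fixed point at $t=2$. There \eqref{eq:path} reads $\Scal(\omega_\phi)=\Sb+\hat f_\phi$, so $\phi\in\Hp_{\Q'}$. The required inequality is \eqref{eq:key}.
\end{proof}

\section{Geodesic stability and $d_1$-coercivity}\label{sec:stab}

\subsection{Completion of the variational characterization}

\begin{proof}[Proof of the equivalences in Theorem~\ref{thm:B}]
Proposition~\ref{prop:nec} gives (i)$\Rightarrow$(ii). Since $N_\Q(\ell_t)=tN_\Q(\ell_1)$ along a ray, (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) are immediate.

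Assume (iv). Each $N_q$ is continuous and $\Eo$ is separable, so $N_\Q=\sup_iN_{q_i}$ for a sequence $q_i\in\Q$. Put $N^j=\max_{i\leq j}N_{q_i}$. By Proposition~\ref{prop:exist} and the convexity of $\Q$, condition (i) follows once some $\M+N^j$ is coercive. Suppose that none is. We extract a ray as in \cite[Proposition~4.2]{Sha26a}.

Choose $\phi_j\in\Eo_0$ with
\[
\M(\phi_j)+N^j(\phi_j)\leq r_j/j-j,\qquad r_j=d_1(0,\phi_j).
\]
Since $\M$ is bounded below on bounded sets, $r_j\to\infty$. Along the unit-speed geodesic $u^j_t$ from $0$ to $\phi_j$, convexity gives $\M(u^j_t)+N^j(u^j_t)\leq t/j$. In particular $\M(u^j_t)\leq t$. By (F3) and the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly to a unit-speed ray $\ell$. Lower semicontinuity gives $\M(\ell_t)+N_{q_i}(\ell_t)\leq0$ for all $i$ and $t$. Hence $\F_\Q\{\ell\}\leq0$, contradicting (iv).

It remains to treat (v). We use two results.
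\begin{itemize}
\item A test configuration $\mathcal T$ determines a geodesic $(\ell_t)_{t\geq0}$ from $0$ with $\M\{\ell\}=\M^{\rm NA}(\mathcal T)$ \cite{BHJ19,Li22} and $\lambda_{\ell_1}=\lambda_{\mathcal T}$ \cite{His16}. Subtracting a multiple of $t$ normalizes it without changing either side of \eqref{eq:alg}.
\item If $\M\{\ell\}<\infty$, there are test configurations $\mathcal T_j$ whose geodesics satisfy $d_1(\ell^j_1,\ell_1)\to0$, with $\limsup\M^{\rm NA}(\mathcal T_j)\leq\M\{\ell\}$. Indeed, by \cite{Li22} the ray $\ell$ is maximal, and the non-Archimedean $K$-energy of its potential is at most $\M\{\ell\}$. One then applies the entropy regularization theorem \cite[Corollary~A]{Tru26}; compare \cite[Section~1.4]{Sha26b}.
\end{itemize}
The first result gives (iii)$\Rightarrow$(v). If $\Q$ is uniformly bounded, then $N_\Q$ is Lipschitz. So the inequality in (v) passes to the limit along $\mathcal T_j$ and gives (iii).
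\end{proof}

\subsection{Contractibility}

\begin{proof}[Proof of the last assertion of Theorem~\ref{thm:B}]
The set $\Hp_\Q/\R$ is open in a Fr\'echet space. By \cite{Pal66}, it suffices to show that every continuous map $\sigma$ from the boundary of a finite-dimensional ball $D$ into it is null-homotopic. Normalize potentials by $E=0$, and extend $\sigma$ to a continuous map $D\to\Hp$.

By compactness there are $q_1,\dots,q_k\in\Q$ and $\varepsilon>0$ such that each $\psi\in\sigma(\partial D)$ satisfies $\|\Scal(\omega_\psi)\|_{q_i,\mu_\psi}\leq1-4\varepsilon$ for some $i$. Define $\Q'$ and $N$ as in Section~\ref{sec:exist}. For $\psi\in\sigma(D)$ and $\phi\in\Eo_0$, put
\[
\mathcal G_\psi(\phi)=\M(\phi)+(1-3\varepsilon)N(\psi,\phi)+\varepsilon'\int_\R d_1(\psi+\tau,\phi)\,e^{-\tau^2}d\tau .
\]
We take $\varepsilon'>0$ so small that the last term changes by at most $\frac\varepsilon2N(\phi,\phi')$ between $\phi$ and $\phi'$.

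For $\psi\in\sigma(\partial D)$, Proposition~\ref{prop:nec} gives $\mathcal G_\psi(\phi)-\mathcal G_\psi(\psi)\geq\frac\varepsilon2N(\psi,\phi)$. So $\psi$ is the only minimizer. The functionals $\mathcal G_\psi$ depend on $\psi$ in a Lipschitz way, uniformly in $\phi$, and are therefore uniformly coercive. By (F3) they have minimizers, on which $d_1(0,\cdot)$ and $\M$ are uniformly bounded.

\emph{Step 1: regularity of minimizers.} By the triangle inequality, a minimizer $\phi_*$ satisfies
\[
\M(\phi_*)\leq\M(\phi)+(1-2\varepsilon)N(\phi_*,\phi)\qquad\text{for all }\phi .
\]
Choose smooth $\psi_j\to\phi_*$ with $\M(\psi_j)\to\M(\phi_*)$. Apply Proposition~\ref{prop:exist} at $\psi_j$ to the profiles $\Sb+(1-\varepsilon)(q_i-\Sb)$; its hypothesis holds by Proposition~\ref{prop:nec}. We obtain smooth $\phi_j\in\Eo_0$ with
\[
\M(\phi_j)+(1-\varepsilon)N(\phi_*,\phi_j)\leq\M(\phi_*)+o(1).
\]
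The two inequalities give $\phi_j\to\phi_*$, with $\M(\phi_j)$ bounded above. Thus, for a uniform $C$, all minimizers lie in the closure of
\[
A=\bigl\{\phi\in\Hp\cap\Eo_0:\ \Ent(\phi)\leq C,\ \ \|\Scal(\omega_\phi)\|_{q,\mu_\phi}\leq1-\varepsilon\text{ for some }q\in\Q'\bigr\}.
\]
We may assume that $\sigma(\partial D)\subset A$. Fix $p>2n$. By (F4), $A$ is bounded in $W^{4,p}$ and its metrics are uniformly positive. So $\overline A$ is compact in $C^3$, and on it the $d_1$- and $C^3$-topologies agree.

\emph{Step 2: uniqueness.} The geodesic $\phi_t$ between two minimizers consists of minimizers, and each convex term of $\mathcal G_\psi$ is affine along it. Hence $d_1(\psi+\tau,\phi_t)$ is affine in $t$ for every $\tau$. For $\phi\in\overline A$,
\[
d_2(\psi,\phi)^2=\int_\R\bigl(d_1(\psi+\tau,\phi)-|\tau|\bigr)d\tau .
\]
For $\phi\in A$ this follows from (F1) and Lemma~\ref{lem:lambda}(a), and it passes to uniform limits. So $d_2(\psi,\phi_t)^2$ is affine in $t$. The CAT(0) inequality for $d_2$ \cite{Dar17} forces $\phi_0=\phi_1$.

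By compactness and lower semicontinuity, the unique minimizer depends continuously on $\psi$. We have therefore extended $\sigma|_{\partial D}$ to a $C^3$-continuous map $\tilde\sigma:D\to\overline A$.

\emph{Step 3: smoothing.} Let $r>0$ be small. Triangulate $D$ finely. To each vertex $x_i$ assign $\phi_i\in A$ close to $\tilde\sigma(x_i)$, with equality on $\partial D$. We arrange that the potentials belonging to one simplex are within $r$ of each other in $C^3$. At $x=\sum t_ix_i$, put
\[
\phi_x=\sum t_i\phi_i,\qquad g_x=\sum t_i\Scal(\omega_{\phi_i}).
\]
The scalar curvature is affine in the fourth derivatives of the potential, with coefficients smooth in its $3$-jet. The $W^{4,p}$-bound therefore gives $\|\Scal(\omega_{\phi_x})-g_x\|_{L^p}=O(r)$.

Near the convex hull of $A$, the map $\phi\mapsto\Scal(\omega_\phi)$ from $W^{4,p}$ to $L^p$ has bounded second derivative. Its linearization has principal part $-\Delta_\phi^2$, with uniformly $C^1$ leading coefficients. The remaining terms are uniformly bounded operators $C^3\to L^p$. By the $L^p$ resolvent estimate \cite{Agm62} and interpolation, the linearization minus a large constant $\Lambda$ has a uniformly bounded inverse. The inverse function theorem gives a unique small solution $w_x$ of
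\[
\Scal(\omega_{\phi_x+w_x})-\Lambda w_x=g_x,\qquad \|w_x\|_{W^{4,p}}=O(r).
\]
By elliptic regularity, $x\mapsto w_x$ is continuous into $C^\infty(X)$.

The new scalar curvature is within $O(r)$ of $g_x$ in $C^0$. The new volume form is within a factor $1+O(r)$ of each $\mu_{\phi_i}$ in the simplex. Lemma~\ref{lem:gauge}(a) and convexity give $\phi_x+w_x\in\Hp_{\Q'}$ for small $r$.

On $\partial D$, as $r$ and the mesh tend to zero, $\phi_x\to\sigma(x)$ and $g_x\to\Scal(\omega_{\sigma(x)})$ uniformly in $C^\infty$. By elliptic regularity, $w_x\to0$ in $C^\infty$. The linear homotopy from $\phi_x+w_x$ to $\sigma(x)$ then stays in $\Hp_\Q$. So $\sigma|_{\partial D}$ is null-homotopic.
\end{proof}

\section{The prescribed scalar curvature equation}\label{sec:presc}

In this section $S=\Scal(\omega)$, and rearrangements refer to $\mu_0$ unless stated otherwise.

\subsection{Linearization operator and its kernel}

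Write $\ddbar=dd^c$. For a K\"ahler potential $\phi\in C^3$, define $Z_t$ by $\iota_{Z_t}\omega_{t\phi}=-d^c\phi$, and let $m_\phi$ be its time-one flow. By Moser's argument, $m_\phi^*\omega_\phi=\omega$. If $\phi\in C^{k+2}$ with $k\geq1$, then $m_\phi$ is a $C^k$-diffeomorphism. The standard variation formula \cite{Don97} is
\begin{equation}\label{eq:lin}
\frac d{dt}\Big|_{t=0}\Scal(\omega_{tu})\circ m_{tu}=-\mathbb Lu .
\end{equation}
Here $\mathbb L$ is the real self-adjoint elliptic operator with $\int u\,\mathbb Lu\,\mu_0=\int|\bar\partial\nabla^{1,0}u|^2\mu_0$. Its kernel consists of the Killing potentials. A nonconstant Killing potential is not constant on any open set.

\begin{lemma}\label{lem:perturb}
Let $q$ be a nonconstant profile with $\|S\|_{q,\mu_0}\leq1$. Suppose that $\int\hat S\,h\,\mu_0<\langle q,h\rangle$ for every nonconstant Killing potential $h$. Then $\Hp_{\{q\}}$ is nonempty.
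\end{lemma}

\begin{proof}
Let $\pi$ be the orthogonal projection onto the finite-dimensional space of Killing potentials of mean zero. The set $\{\pi g:\ g\in C^\infty,\ \|g\|_{q,\mu_0}<1\}$ is convex, and it contains $\pi S$. Otherwise a separating functional $h\neq0$ and Lemma~\ref{lem:gauge}(c) would give $\langle q,h\rangle\leq\int\hat S\,h\,\mu_0$.

So there is a smooth $g$ of mean $\Sb$ with $\|g\|_{q,\mu_0}<1$ and $g-S\perp\ker\mathbb L$. Solve $-\mathbb Lu=g-S$. By \eqref{eq:lin},
\[
\Scal(\omega_{tu})\circ m_{tu}=(1-t)S+tg+O(t^2)
\]
uniformly on $X$. The map $m_{tu}$ carries $\mu_0$ to $\mu_{tu}$. Hence
\[
\|\Scal(\omega_{tu})\|_{q,\mu_{tu}}\leq1-t\bigl(1-\|g\|_{q,\mu_0}\bigr)+O(t^2),
\]
which is less than $1$ for small $t>0$.
\end{proof}

\begin{lemma}\label{lem:killing}
Let $S$ be nonconstant and $q=S^*$. Then $\F_q$ is $d_1$-coercive if and only if $\omega$ is not of Killing type.
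\end{lemma}

\begin{proof}
Suppose that $S=G\circ h$ as in the definition, with $\bar h=0$. Then $\int\hat S\,h\,\mu_0=\langle q,h\rangle$. The gradient flow of $h$ gives a smooth ray $\ell$ with $\dot\ell_0=h$ and $\M(\ell_t)=-t\int\hat S\,h\,\mu_0$. So $\F_q$ vanishes along $\ell$ and is not coercive.

Conversely, suppose that $\F_q$ is not coercive. By Proposition~\ref{prop:nec} and Lemma~\ref{lem:perturb}, some nonconstant Killing potential satisfies $\int\hat S\,h\,\mu_0=\langle q,h\rangle$. Then
\[
\bigl(S(x)-S(y)\bigr)\bigl(h(x)-h(y)\bigr)\geq0\qquad\text{for all }x,y .
\]
Otherwise, exchanging the values of $S$ on two small sets of equal measure would violate the Hardy--Littlewood inequality. If $h(x)=h(y)$ and $S(x)<S(y)$, it follows that $h$ is constant on the nonempty open set $\{S(x)<S<S(y)\}$. This is impossible, so $S$ is a nondecreasing function of $h$.
\end{proof}

\begin{lemma}\label{lem:generic}
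There is $u\in C^\infty(X)$ such that, for all small $t\neq0$, the metric $\omega_{tu}$ has no nonconstant Killing potential.
\end{lemma}

\begin{proof}
The space $\mathfrak g$ of real holomorphic vector fields is finite dimensional, and so is $W=\{\mathcal L_\xi\omega:\xi\in\mathfrak g\}$. Choose a finite set $Y$ on which no nonzero element of $W$ vanishes identically, and a ball $U$ disjoint from $Y$. By the identity theorem, there is a finite set $Y'\subset U$ on which no nonzero element of $\mathfrak g$ vanishes identically. Let $u\in C_c^\infty(U)$ have a nondegenerate critical point at each point of $Y'$.

Suppose that $\xi\in\mathfrak g$ preserves $\omega_{tu}$, with $t\neq0$. Then $\ddbar(\xi u)=-t^{-1}\mathcal L_\xi\omega$ lies in $W$ and vanishes on $Y$, so it is zero. Hence $\xi u$ is constant. At the points of $Y'$ we get $0=d(\xi u)=\operatorname{Hess}u(\xi,\cdot)$. So $\xi$ vanishes on $Y'$, and $\xi=0$.
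\end{proof}

\subsection{From majorization to an exact solution}

\begin{lemma}\label{lem:weak}
Let $f\in C^\infty(X)$ satisfy $\bar f=\Sb$ and $Q_S\leq Q_f$. Then there are Hamiltonian diffeomorphisms $\theta_j$ of $(X,\omega)$ such that $f\circ\theta_j\to S$ weakly in $L^2$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the set of measurable functions with the same distribution as $f$. Its weak closure is convex \cite[Theorem~6]{Bur87}. For $v\in L^2$,
\[
\int Sv\,\mu_0\leq\int_0^1S^*v^*\,ds\leq\int_0^1f^*v^*\,ds=\sup_{g\in\mathcal R}\int gv\,\mu_0 .
\]
By the Hahn--Banach theorem, $S$ lies in the weak closure of $\mathcal R$.

Katok's lemma \cite[\S3]{Kat73} (see also \cite{Lem20a}) states the following. If $(A_i)$ and $(B_i)$ are finite Borel partitions of $X$ with $\mu_0(A_i)=\mu_0(B_i)$, then some Hamiltonian diffeomorphism $\theta$ makes all $\mu_0(\theta(A_i)\triangle B_i)$ arbitrarily small. Apply it to the preimages of short intervals under $g\in\mathcal R$ and under $f$. This shows that the functions $f\circ\theta$ are $L^2$-dense in $\mathcal R$. The weak topology is metrizable on bounded sets, which gives the sequence.
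\end{proof}

\begin{proposition}\label{prop:exact}
Suppose that $\ker\mathbb L=\R$. Then \eqref{eq:main} has a smooth solution for every $f\in C^\infty(X)$ with $\bar f=\Sb$ and $Q_S\leq Q_f$.
\end{proposition}

\begin{proof}
Fix $0<\gamma<1-2n/p$, and let $\mathcal B=\{F\in C^{1,\gamma}:\bar F=0\}$. By the inverse function theorem, each small $F\in\mathcal B$ determines a small $\phi\in C^{3,\gamma}$ of mean zero with $\mu_\phi$ proportional to $e^F\mu_0$. Moreover $\phi=\Delta_0^{-1}F+O(\|F\|^2)$.

For a smooth $g$ of mean $\Sb$, define $T_gF\in\mathcal B\cap W^{2,p}$ by
\[
\Delta_\phi(T_gF)=\tr_\phi\Ric(\omega)-g\circ m_\phi^{-1}.
\]
The right side has $\mu_\phi$-mean zero, since $m_\phi^*\mu_\phi=\mu_0$. On a small closed ball, $T_g$ is continuous, and it is bounded in $W^{2,p}$ in terms of $\sup|g|$ alone. So $T_g$ is compact.

At a fixed point the right side is $C^1$. Hence $F\in C^{2,\gamma}$, $\phi\in C^{4,\gamma}$ and $m_\phi\in C^2$. Iterating shows that $\phi$ is smooth, and $\Scal(\omega_\phi)\circ m_\phi=g$. It remains to find a fixed point for a suitable $g=f\circ\theta$.

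\emph{Step 1: the map $T_S$.} In $C^0$ we have
\[
\tr_\phi\Ric(\omega)-S\circ m_\phi^{-1}=R\phi+O(\|\phi\|_{C^3}^2),
\]
where $R$ is a linear differential operator of second order with smooth coefficients. Consequently
\[
T_SF=KF+O(\|F\|^2)\quad\text{in }\mathcal B,\qquad K=\Delta_0^{-1}R\,\Delta_0^{-1},
\]
and $K$ is compact on $\mathcal B$. Formula \eqref{eq:lin} says that $\Delta_0^2-R=\mathbb L$. If $F=KF$, then $\Delta_0^{-1}F$ is an element of $\ker\mathbb L$ of mean zero, so $F=0$. Thus $I-K$ is invertible.

\emph{Step 2: weak approximation.} Let $g_j=f\circ\theta_j$ be as in Lemma~\ref{lem:weak}. For $F$ in the ball, put $w=T_{g_j}F-T_SF$. These functions are uniformly bounded in $W^{2,p}$, so the functions $w\circ m_\phi$ lie in a fixed compact subset of $C^0$. Therefore
\[
\int|\partial w|^2_{\omega_\phi}\,\mu_\phi=\int(w\circ m_\phi)(g_j-S)\,\mu_0\longrightarrow0
\]
uniformly in $F$. The embedding $W^{2,p}\subset C^{1,\gamma}$ is compact, so $T_{g_j}\to T_S$ uniformly on the ball.

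\emph{Step 3: the fixed point.} The map $F\mapsto(I-K)^{-1}(T_{g_j}F-KF)$ is compact. On the ball of radius $r$, its values have norm at most $Cr^2+o(1)$ as $j\to\infty$. For small $r$ and large $j$ it maps this ball into itself. Schauder's theorem gives a fixed point, which satisfies $F=T_{g_j}F$. Then $\phi$ and $\Psi=m_\phi\circ\theta_j^{-1}$ solve \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Conditions (ii)--(v) are equivalent by Theorem~\ref{thm:B} with $\Q=\{q\}$.

If $\phi$ solves \eqref{eq:main}, then $\Scal(\omega_\phi)$ has profile $q$. Apply Lemma~\ref{lem:killing} with reference metric $\omega_\phi$. It shows that (ii) holds exactly when this solution is not of Killing type. This gives (i)$\Rightarrow$(ii). It also gives the last assertion, because $\F_q$ is bounded below by Proposition~\ref{prop:nec}.

Assume (ii). Theorem~\ref{thm:B} gives $\psi\in\Hp_{\{q\}}$. This set is open, so by Lemma~\ref{lem:generic} we may assume that $\omega_\psi$ has no nonconstant Killing potential. The function $f\circ m_\psi^{-1}$ has profile $q$ on $(X,\mu_\psi)$. Apply Proposition~\ref{prop:exact} to it with reference metric $\omega_\psi$, and compose the resulting diffeomorphism with $m_\psi$. This solves \eqref{eq:main}. By the previous paragraph, the solution is not of Killing type.
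\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Bounds on the scalar curvature}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
For finite $a<\Sb<b$, put $s_0=(b-\Sb)/(b-a)$. Let $q_{a,b}$ be the profile equal to $a$ on $(0,s_0)$ and to $b$ on $(s_0,1)$. Then
\[
Q_{q_{a,b}}(s)=\min\bigl\{(\Sb-a)s,\ (b-\Sb)(1-s)\bigr\}.
\]
By concavity, a function $g$ of mean $\Sb$ satisfies
\begin{equation}\label{eq:box}
\|g\|_{q_{a,b},\mu}=\max\Bigl\{\frac{\Sb-\inf g}{\Sb-a},\ \frac{\sup g-\Sb}{b-\Sb}\Bigr\}.
\end{equation}
By \eqref{eq:Q}, $N_{q_{a,b}}(\phi)=(b-a)Q_{\lambda_\phi}(s_0)=N_{a,b}(\phi)$.

(1) Let $\Q$ be the set of nonconstant profiles with values in $[a,b]$, where now $a$ or $b$ may be infinite. By \eqref{eq:box}, $\Hp_\Q$ is the set where $a<\Scal<b$. For the same reason, $N_\Q$ is the supremum of $N_{a',b'}$ over finite $a',b'$ with $a\leq a'<\Sb<b'\leq b$. This supremum is $N_{a,b}$. In the infinite cases, this follows from the endpoint slopes of $Q_{\lambda_\phi}$ and Lemma~\ref{lem:lambda}(b). Theorem~\ref{thm:B} now applies.

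(2) Suppose first that some metric, which we take as $\omega$, has scalar curvature $S$ with range $[a,b]$. Then $a<\Sb<b$ and $\|S\|_{q_{a,b},\mu_0}=1$. Suppose that a nonconstant Killing potential satisfies $\int\hat S\,h\,\mu_0=\langle q_{a,b},h\rangle$. For a suitable $\tau$,
\[
\int\hat S\,(h-\tau)\,\mu_0=\int\bigl[(b-\Sb)(h-\tau)_++(\Sb-a)(h-\tau)_-\bigr]\mu_0 .
\]
So $S=b$ on $\{h>\tau\}$ and $S=a$ on $\{h<\tau\}$. The union of these sets is dense, which contradicts the continuity of $S$ on the connected manifold $X$. Lemma~\ref{lem:perturb} therefore gives a metric with $a<\Scal<b$, and (1) gives stability.

Conversely, let $\omega_\psi$ satisfy $a<\Scal(\omega_\psi)<b$. Choose smooth positive probability measures $\nu_k$ with $\int f\,d\nu_k=\Sb$ that concentrate at a minimum point and a maximum point of $f$. The profiles $q_k$ of $f$ on $(X,\nu_k)$ converge to $q_{a,b}$ in $L^1$. Convergence at $s_0$ and concavity give $Q_{q_k}\geq(1-o(1))Q_{q_{a,b}}$. So $\psi\in\Hp_{\{q_k\}}$ for large $k$, and $\F_{q_k}$ is coercive. By Moser's theorem there is a diffeomorphism $\theta$ with $\theta^*\nu_k=\mu_0$. Now apply Theorem~\ref{thm:A} to $f\circ\theta$.
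\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
For $r>0$, let $\Q_r$ be the convex set of nonconstant profiles with $\|q-\Sb\|_{L^p}\leq r$. Then
\[
\Hp_{\Q_r}=\bigl\{\phi\in\Hp:\ \|\Scal(\omega_\phi)-\Sb\|_{L^p(\mu_\phi)}<r\bigr\}.
\]
The inclusion $\subset$ holds because majorization decreases $L^p$-norms. For the other inclusion, dilate the profile of $\Scal(\omega_\phi)$ about $\Sb$; a constant is strictly majorized by any member of $\Q_r$.

Duality and the Hardy--Littlewood inequality give $N_{\Q_r}(\ell_1)=r|\ell|_{p'}$. By Theorem~\ref{thm:B}, $r$ exceeds the infimum exactly when $\M\{\ell\}+r|\ell|_{p'}>0$ for every ray. This is the stated formula, and the same theorem gives contractibility. For $p=\infty$, the set $\Q_r$ is uniformly bounded and $\inf_c\|\lambda-c\|_{L^1}\geq\frac12\|\lambda-\bar\lambda\|_{L^1}$. So condition (v) gives the statement about test configurations.
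\end{proof}

\subsection{Metrics of one sign in every K\"ahler class}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
Let $\Xi=\theta+\ddbar\chi$ be a positive current, with $\theta$ smooth and closed and $\chi\leq0$. Since $\ddbar\phi\wedge\Theta_\phi=\omega_\phi^n-\omega^n$, every $\phi\in\Hp$ satisfies
\begin{equation}\label{eq:parts}
nE^\theta(\phi)=\frac1{\alpha^n}\int\phi\,\Xi\wedge\Theta_\phi-\int\chi\,\mu_\phi+\int\chi\,\mu_0 .
\end{equation}

(1) Take $\theta=-\Ric(\omega)$. The current $\Xi$ is nonzero, so $\Sb<0$. For smooth $\phi\geq0$, \eqref{eq:parts} gives $nE^\theta(\phi)\geq\int\chi\,\mu_0$. By decreasing smooth approximation, this holds for all nonnegative $\phi\in\Eo$.

If $\phi$ is unbounded below, then $N_{-\infty,0}(\phi)=\infty$. Otherwise normalize $\inf\phi=0$. By \eqref{eq:CT},
\[
\M(\phi)+N_{-\infty,0}(\phi)=\Ent(\phi)+nE^\theta(\phi)\geq\Ent(\phi)-C .
\]
The two outer expressions are unchanged by adding constants. So $\M+N_{-\infty,0}$ is coercive by \eqref{eq:Tian}, and Corollary~\ref{cor:C} applies.

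(2) Take $\theta=\Ric(\omega)$, so that $\Sb>0$. For smooth $\phi$ with $\sup\phi=0$, \eqref{eq:CT} and \eqref{eq:parts} give
\[
\M(\phi)+N_{0,\infty}(\phi)=\Ent(\phi)-nE^\theta(\phi)\geq\Ent(\phi)+\int\chi\,\mu_\phi .
\]
By Jensen's inequality, $-p\int\chi\,\mu_\phi\leq\Ent(\phi)+\log\int e^{-p\chi}\mu_0$. Hence $\M+N_{0,\infty}\geq(1-1/p)\Ent-C$ on $\Hp$. This extends to $\Eo$ by (F3) and the continuity of $\sup$. We conclude by \eqref{eq:Tian} and Corollary~\ref{cor:C}.
\end{proof}

\end{document}
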